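\documentclass[12pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
}

\def\cqfd{{$\diamond$}}
\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\R{{\mathbb{R}}}
\def\A{{\mathbb{A}}}
\def\Gm{{\mathbb{G}}_m}
\def\cZ{{\mathcal Z}}
\def\cM{{\mathcal M}}
\def\Sym{{\rm Sym}\,}
\def\Li{{\rm Li}}

\title{Counting Square-Tiled Surfaces\\ with Multiple Zeta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}

We study the asymptotic number of square-tiled surfaces whose
horizontal cylinders are glued together in a prescribed way. Its
leading coefficient is the contribution of one cylinder diagram to the
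Masur--Veech volume of a stratum.

For Abelian differentials we prove Zorich's conjecture in its strong
form: the contribution of every diagram is a rational linear
combination of multiple zeta values, of weight at most the dimension
of the stratum. For quadratic differentials the same holds with
alternating multiple zeta values.

We write the contribution as an integral over a space of gluings of
circles and show that this integral is a period of a mixed Tate motive
over $\Z$ or $\Z[1/2]$. The argument also proves Dupont's conjecture
on conical sums with a totally unimodular matrix.

\end{abstract}

\section{From square-tiled surfaces to diagrams}

This section recalls how a square-tiled surface is cut into cylinders,
and how the count of such surfaces splits according to the way the
cylinders are glued. The construction is classical; details can be
found in~\cite{Zorich,DGZZ,DGY}.

\begin{definition}
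A {\em square-tiled surface} is a closed connected oriented surface
obtained from finitely many unit squares by gluing their sides in
pairs, using translations and half-turns. It is {\em Abelian} if only
translations are used. It is {\em quadratic} if it cannot be made
Abelian by turning some of the squares upside down.
\end{definition}

The vertices with cone angle different from $2\pi$ are called {\em
singular}. Let $g$ be the genus and $s$ the number of singular points;
we always assume $s \geq 1$. The surface is an integer point of a
stratum of Abelian or quadratic differentials. The complex dimension
of this stratum is
$$
d = 2g+s-1 \quad \mbox{(Abelian case)}, \qquad
d = 2g+s-2 \quad \mbox{(quadratic case)}.
$$

The horizontal segments issuing from the singular points form the {\em
critical graph}. Its complement is a union of $k$ open cylinders, so
the graph has $2g+s-2$ edges. Each cylinder has two boundary
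components, and each of these is divided into {\em arcs} by the
singular points. Every edge of the critical graph is obtained by
gluing two arcs. In the Abelian case every cylinder has a top and a
bottom, and a top arc is always glued to a bottom arc.

\begin{definition}
The {\em diagram} $\Delta$ of a square-tiled surface consists of the
set of its cylinders, the cyclically ordered sets of arcs on their
boundary components, and the pairing of the arcs. In the Abelian case
it also records which boundary components are the tops. All lengths
are forgotten.
\end{definition}

Let us see what is needed to recover the surface. Denote by $x_a$ the
length of the edge $a$. The lengths $b_i(x)$ and $t_i(x)$ of the two
boundary components of the $i$th cylinder are sums of some of the
$x_a$. (In the Abelian case $b_i$ is the bottom and $t_i$ the top.)
They must satisfy
\begin{equation} \label{balance}
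b_i(x) = t_i(x), \qquad i = 1, \dots, k.
\end{equation}
We write $L_i(x)$ for the common value. Given a solution in positive
integers, it remains to choose, for each cylinder, a height
$h_i \geq 1$ and one of the $L_i$ possible twists. The surface then
has $h_1L_1 + \dots + h_kL_k$ squares. Two choices give isomorphic
surfaces exactly when they differ by an element of the symmetry group
$\Sym \Delta$ of the diagram.

Denote by $P_\Delta(M)$ the number of surfaces with diagram $\Delta$
and at most $M$ squares, each weighted by the inverse of the order of
its automorphism group.

\begin{definition}
The {\em contribution} of $\Delta$ is
$c(\Delta) = \lim\limits_{M \to \infty} M^{-d} P_\Delta(M)$.
\end{definition}

A stratum has finitely many diagrams. Its Masur--Veech volume is the
sum of their contributions, times a rational factor that depends on
conventions. Our problem is to find what kind of number a single
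contribution is. The answer (Theorems~\ref{abelian}
and~\ref{quadratic}) involves the following series.

\begin{definition}
Let $s_1, \dots, s_r$ be positive integers and
$\varepsilon_1, \dots, \varepsilon_r = \pm 1$, with
$(s_r, \varepsilon_r) \neq (1,1)$. The number
$$
\sum_{0 < m_1 < \dots < m_r}
\frac{\varepsilon_1^{m_1} \cdots \varepsilon_r^{m_r}}
{m_1^{s_1} \cdots m_r^{s_r}}
$$
is an {\em alternating multiple zeta value} of {\em weight}
$s_1 + \dots + s_r$. If all the signs equal $1$, it is a {\em multiple
zeta value} and is denoted by $\zeta(s_1, \dots, s_r)$. As usual, $1$
is the multiple zeta value of weight~$0$.
\end{definition}

We denote by $\cZ^{(1)}_w$ the $\Q$-span of the multiple zeta values
of weight $w$, and by $\cZ^{(2)}_w$ that of the alternating ones. For
$N = 1, 2$ we put
$\cZ^{(N)}_{\leq w} = \cZ^{(N)}_0 + \dots + \cZ^{(N)}_w$.

\section{Integrals over gluings of circles}

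The boundary components of the cylinders are polygons with unit sides,
and the critical graph is glued from these polygons. Panov and
Zvonkine~\cite{PanZvo}, counting meromorphic functions with critical
points of large multiplicities, replaced large polygons by circles.
The gluings of a given topological type then form a cell whose
coordinates are lengths of arcs, and a marked point on a circle adds
one more coordinate. We apply this to diagrams.

Integrals over edge lengths have long been used for square-tiled
surfaces too. Usually one integrates over the lengths first and is
left with a series over the heights. We will sum over the heights
first and stay on the space of gluings, where the arithmetic is much
simpler.

Let $\Lambda$ be the lattice of integer solutions of~(\ref{balance}).
Its rank is $d-k$. Indeed, in a nontrivial linear relation between the
forms $b_i - t_i$ all coefficients have the same absolute value,
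because the surface is connected. Their signs select a top for every
cylinder so that tops are glued to bottoms. Hence there is one
relation in the Abelian case and none in the quadratic case.

\begin{definition}
The {\em space of gluings} $C(\Delta)$ is the open cone of positive
real solutions of~(\ref{balance}). It carries the Lebesgue measure
$dx$ for which $\Lambda$ has covolume~$1$.
\end{definition}

\begin{proposition} \label{integral}
The limit $c(\Delta)$ exists, and
$$
c(\Delta) = \frac{I(\Delta)}{d! \; |\Sym \Delta|}, \qquad
\mbox{where} \quad
I(\Delta) = \int_{C(\Delta)} \prod_{i=1}^k \frac{L_i}{e^{L_i}-1} \; dx .
$$
\end{proposition}

\begin{example}
The Abelian stratum of genus $2$ with one singular point has $d=4$ and
two diagrams~\cite{Zorich}. The first has one cylinder, three edges
and three symmetries, and $I = 3\zeta(4)$. The second has two
cylinders, of lengths $x$ and $x+y$, and no nontrivial symmetries. For
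it
$$
I = \int_0^\infty \!\!\! \int_0^\infty
\frac{x(x+y) \, dx \, dy}{(e^x-1)(e^{x+y}-1)}
= 2\zeta(1,3) + \zeta(2,2).
$$
The two contributions add up to $\pi^4/960$. Multiplying by $2d$ we
get the known volume $\pi^4/120$.
\end{example}

\paragraph{Proof of Proposition~\ref{integral}.}
We have $\sum L_i = \sum x_a$ and $L/(e^L-1) \leq e^{-L/2}$, so
$I(\Delta)$ is finite. Write $C = C(\Delta)$. For a vector of heights
$h$ put
$$
P_h(M) = \sum_{\substack{x \in C \cap \Lambda \\ h \cdot L(x) \leq M}}
\; \prod_i L_i(x), \qquad
Q_h = \int_{\substack{x \in C \\ h \cdot L(x) \leq 1}}
\; \prod_i L_i(x) \, dx .
$$
Then $|\Sym \Delta| \, P_\Delta(M) = \sum_h P_h(M)$. For fixed $h$ the
quantity $M^{-d}P_h(M)$ is a Riemann sum over a bounded polytope, and
it tends to $Q_h$. By homogeneity,
$$
d! \, Q_h = \int_C \prod_i L_i \, e^{-h_iL_i} \, dx ,
$$
and therefore $\sum_h Q_h = I(\Delta)/d!$.

It remains to exchange the limit with the sum over $h$. Choose a
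translate $\Pi$ of a fundamental parallelepiped of $\Lambda$ that lies
inside $C$. For $x \in C \cap \Lambda$ we have $L_i(x) \geq 1$. So
there is a constant $K$, depending only on $\Pi$, such that
$L_i(x) \leq L_i(y) \leq K L_i(x)$ for all $y \in x + \Pi$. The sets
$x + \Pi$ are disjoint, lie in $C$ and have volume $1$. It follows
that $P_h(M) \leq (KM)^d Q_h$ for all $h$ and $M$, and dominated
convergence applies. \cqfd

\bigskip

The numerators $L_i$ can be removed by marking points. On one boundary
circle of each cylinder, fix a singular point and mark another,
variable, point. The two points cut the circle into parts of lengths
$\tau_i$ and $\tau'_i$. The {\em marked gluings} are the positive
solutions of the system
\begin{equation} \label{marked}
b_i(x) = L_i, \qquad L_i = \tau_i + \tau'_i, \qquad
\tau_i + \tau'_i = t_i(x) \qquad (1 \leq i \leq k)
\end{equation}
in the unknowns $x_a$, $L_i$, $\tau_i$, $\tau'_i$. They form a cone
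$\widetilde C(\Delta)$. The integer solutions form a lattice
$\widetilde\Lambda \simeq \Lambda \oplus \Z^k$ of rank $d$, and
\begin{equation} \label{markedint}
I(\Delta) = \int_{\widetilde C(\Delta)}
\frac{dx \, d\tau}{(e^{L_1}-1) \cdots (e^{L_k}-1)} .
\end{equation}
Both the walls of the cone and the denominators are given by the
unknowns of~(\ref{marked}), viewed as linear forms on
$\widetilde\Lambda$. We need one property of these forms.

\begin{definition}
Let $\Lambda$ be any lattice of rank $n$, and let
$\ell_1, \dots, \ell_m \in \Lambda^*$ be nonzero forms that span
$\Lambda^* \otimes \Q$. They form a {\em system of level $N$} if any
$n$ linearly independent forms among them generate a subgroup that
contains $N\Lambda^*$. Equivalently, whenever $n$ independent forms of
the system take integer values at $y \in \Lambda \otimes \R$, we have
$Ny \in \Lambda$.
\end{definition}

\begin{proposition} \label{level}
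The forms $x_a$, $L_i$, $\tau_i$, $\tau'_i$ on $\widetilde\Lambda$ are
a system of level $1$ if $\Delta$ is Abelian, and of level $2$ if
$\Delta$ is quadratic.
\end{proposition}

\paragraph{Proof.}
This is the usual argument for incidence matrices. Every unknown
occurs exactly twice in~(\ref{marked}). So we can draw a graph whose
vertices are the $3k$ equations and whose edges are the unknowns. An
unknown that occurs twice in one equation is a loop.

Let $y$ be a real solution at which $d$ independent forms take integer
values. Let $G$ be the subgraph formed by the edges on which $y$ is
not an integer. A solution supported on $G$ vanishes on our $d$ forms,
so it is zero. Therefore no connected component of $G$ has more edges
than vertices. On the other hand, $G$ has no vertex of degree $1$,
since an equation cannot contain exactly one non-integer term. Thus
every component of $G$ is a cycle.

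Along such a cycle the equations say that consecutive values of $y$
agree modulo $\Z$ up to a sign. If the product of these signs were
$1$, then suitable numbers $\pm 1$ on the edges of the cycle would be
a nonzero solution supported on $G$. So the product is $-1$, and
$y \equiv -y$ modulo $\Z$ on the cycle. This proves that
$2y \in \widetilde\Lambda$.

In the Abelian case every unknown occurs once on a left-hand side and
once on a right-hand side. The graph is then oriented, and the
solutions are its flows. Every cycle carries a nonzero flow, so $G$ is
empty and $y \in \widetilde\Lambda$. \cqfd

\bigskip

The next theorem is proved in Section~\ref{toric}.

\begin{theorem} \label{periods}
Let $\ell_1, \dots, \ell_m$ be a system of level $N \in \{1,2\}$ on a
lattice $\Lambda$ of rank $n$, and let $C$ be the cone where all the
$\ell_j$ are positive. Let $F$ be a polynomial with rational
coefficients in the functions $e^{\lambda}$, $\lambda \in \Lambda^*$,
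and $1/(e^{\ell_j}-1)$. If $F$ is absolutely integrable on $C$, then
$$
\int_C F \, dx \; \in \; \cZ^{(N)}_{\leq n}.
$$
If, moreover, $F = \prod_{j \in S} (e^{\ell_j}-1)^{-1}$ and the forms
$\ell_j$, $j \in S$, are linearly independent, then the integral
belongs to $\cZ^{(N)}_n$.
\end{theorem}

For the forms $x_i$ and $x_i - x_j$ on $\Z^n$ these integrals are the
periods of the moduli space of curves of genus $0$ with $n+3$ marked
points. In that case the first assertion is a theorem of
Brown~\cite{BrownM0n}.

\section{Contributions of diagrams}

Multiple zeta values first appeared in this problem in Zorich's
computations in small genus~\cite{Zorich}. His conjecture, recorded
in~\cite{DGZZ}, says that the total contribution of the diagrams with
$k$ cylinders is always a rational combination of multiple zeta
values. Its strong form says the same of each diagram. The question is
quoted as open, in the setting of quadratic differentials,
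in~\cite{DGY}.

As far as we know, the earlier results are the following. The sum over
all diagrams of an Abelian stratum lies in $\Q\pi^{2g}$, by Eskin and
Okounkov~\cite{EskOko}. Yakovlev~\cite{Yakovlev} proved the same for
the sum over the diagrams with $k$ cylinders when there is only one
singular point. Diagrams with one cylinder give rational multiples of
$\zeta(d)$~\cite{DGZZ}. Abelian diagrams with two cylinders can be
treated directly, and the case of three cylinders is credited
in~\cite{DGZZ} to Allombert and Delecroix. For an arbitrary diagram, a
theorem of Terasoma~\cite{Terasoma} expresses the series over the
heights through multiple polylogarithms at roots of unity, but it
gives no uniform bound on the order of these roots.

\begin{theorem} \label{abelian}
Let $\Delta$ be a diagram in an Abelian stratum of dimension $d$. Then
$c(\Delta)$ is a rational linear combination of multiple zeta values
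of weight at most $d$. If the critical graph is connected, only values
of weight exactly $d$ are needed.
\end{theorem}

\begin{example}
Take three cylinders, divide the top of each into two arcs, and glue
these arcs to the bottoms of the two other cylinders. We get a diagram
of genus $3$ with two singular points and a connected critical graph;
here $d=7$. Let $x_{ij}$ be the edge between the top of the $i$th
cylinder and the bottom of the $j$th. The equations are
$x_{12}-x_{21} = x_{23}-x_{32} = x_{31}-x_{13}$. The sign of this
difference cuts $C(\Delta)$ into two simplicial cones. Integrating
over the lengths first, we find
$$
I(\Delta) = - \sum_{h_1,h_2,h_3 \geq 1}
\frac{\partial^3}{\partial h_1 \partial h_2 \partial h_3} \;
\frac{2}{(h_1+h_2)(h_1+h_3)(h_2+h_3)(h_1+h_2+h_3)} .
$$
The first three forms in the denominator have determinant $\pm 2$, so
from this series one would expect alternating sums. The theorem says
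that $I(\Delta) \in \cZ^{(1)}_7$. No such determinant occurs on the
space of gluings.
\end{example}

\paragraph{Proof of Theorem~\ref{abelian}.}
By Proposition~\ref{integral}, $c(\Delta)$ is a rational multiple of
the convergent integral~(\ref{markedint}). By Proposition~\ref{level},
Theorem~\ref{periods} applies to this integral with $N=1$ and $n=d$.

For the second assertion we must check that $L_1, \dots, L_k$ are
linearly independent when the critical graph is connected. Suppose
that $\sum c_iL_i$ vanishes on the solutions of~(\ref{balance}). Then
there are numbers $\theta_i$ such that
$\sum c_i t_i = \sum \theta_i (t_i - b_i)$ identically in $x$. Write
$\theta_i$ on the bottom of the $i$th cylinder and $\theta_i - c_i$ on
its top. Comparing the coefficients of $x_a$, we see that the two
circles glued along $a$ carry the same number. Going around a singular
point, we see that all circles passing through it carry the same
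number. Since the graph is connected, all the numbers are equal, and
so all $c_i$ vanish. \cqfd

\begin{corollary}
In any connected component of an Abelian stratum of dimension $d$, the
contribution of the surfaces with $k$ cylinders to the Masur--Veech
volume belongs to $\cZ^{(1)}_{\leq d}$.
\end{corollary}

\paragraph{Proof.}
The real lengths, heights and twists of a given diagram range over a
connected set. So every diagram belongs to a single component, and we
sum over those that belong to ours. \cqfd

\bigskip

Now we pass to quadratic differentials.

\begin{theorem} \label{quadratic}
Let $\Delta$ be a diagram in a quadratic stratum of dimension $d$.
Then $c(\Delta)$ is a rational linear combination of alternating
multiple zeta values of weight at most $d$.
\end{theorem}

\paragraph{Proof.}
Apply Theorem~\ref{periods} to the integral~(\ref{markedint}), this
time with $N=2$. \cqfd

\begin{example} \label{ex:alt}
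Consider the following diagram on a torus with one cone angle $5\pi$
and three cone angles $\pi$; it is one of those listed
in~\cite[Table~1]{DGY}. One boundary of the first cylinder consists of
two arcs glued to each other. The other boundary consists of four
arcs. Two adjacent ones are glued to each other, and the remaining two
are glued to the two boundaries of a second cylinder. Then $L_2 = x$
and $L_1 = 2x+2y$, so that
$$
I(\Delta) = \sum_{0<m<n} \bigl(1+(-1)^m\bigr)
\left( \frac{2}{mn^3} + \frac1{m^2n^2} \right).
$$
The known values of alternating double sums of weight $4$ give
$$
I(\Delta) = 4\,\Li_4(1/2) + \frac{\log^4 2}{6}
- \frac{\pi^2 \log^2 2}{6} - \frac{13\pi^4}{1440} = 0.4386\ldots
$$
The period conjecture for mixed Tate motives over $\Z[1/2]$ predicts
that there are no linear relations between different weights, and that
$\pi^4$, $\pi^2\log^2 2$, $\log^4 2$, $\zeta(3)\log 2$, $\Li_4(1/2)$
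are independent over $\Q$. Since $\cZ^{(1)}_4 = \Q\pi^4$, this
conjecture implies that the word ``alternating'' cannot be removed
from Theorem~\ref{quadratic}.
\end{example}

We do not know whether the alternating values cancel in the sum over
all quadratic diagrams with $k$ cylinders. Note also that our proof
gives neither the rational coefficients nor a bound on the depth $r$
in terms of $k$.

\bigskip

Theorem~\ref{periods} has an application that does not involve
surfaces. Let $(a_{ij})$ be a $p \times q$ matrix of nonnegative
integers without zero rows. Its {\em conical sum} is
$$
\sum_{h_1, \dots, h_q \geq 1} \;
\prod_{i=1}^p \frac1{a_{i1}h_1 + \dots + a_{iq}h_q} .
$$
Rows may be repeated. The case $N=1$ of the next statement is that of
totally unimodular matrices. It was conjectured by Dupont, and a
version for higher levels was proposed by Panzer; see~\cite{Zerbini}.

\begin{corollary} \label{conical}
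Let $N \in \{1,2\}$. Suppose that the inverse of every invertible
square submatrix of $(a_{ij})$ has entries in $\frac1N \Z$. If the
conical sum converges, it belongs to $\cZ^{(N)}_{\leq p}$.
\end{corollary}

\paragraph{Proof.}
Put $\ell_j(x) = \sum_i a_{ij}x_i$. These forms are nonzero, since the
sum converges. Writing each factor $1/v$ as $\int_0^\infty e^{-vx}dx$
and summing over $h$, we turn the sum into the integral of
$\prod_j (e^{\ell_j}-1)^{-1}$ over the positive orthant of $\R^p$.

A set of $p$ independent forms among the $x_i$ and $\ell_j$ consists
of the $\ell_j$, $j \in J$, and the $x_i$, $i \notin I$, where the
submatrix with rows $I$ and columns $J$ is invertible. If these forms
take integer values at $y$, then the hypothesis gives $Ny \in \Z^p$.
So the system has level $N$, and Theorem~\ref{periods} applies. \cqfd

\begin{example}
Let the rows be the positive roots of a root system, written in the
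basis of simple roots and repeated any number of times. The conical
sums are then the values of a Witten multiple zeta function. In type
$A$, a maximal independent set of roots is a spanning tree and
generates the root lattice. In types $B$, $C$, $D$, realized in $\Z^q$
in the usual way, such a set generates a lattice containing $2\Z^q$.
Apply this to the rows of an invertible submatrix, completed by the
simple roots of the omitted columns. We see that
Corollary~\ref{conical} holds with $N=1$ in type $A$ and with $N=2$ in
the other three types, in every rank. For $\mathfrak{sl}(4)$ and
$\mathfrak{so}(5)$ these conclusions were obtained
in~\cite{ZhaZho,Zhao}.
\end{example}

\section{Toric integrals} \label{toric}

Here we prove Theorem~\ref{periods}. The plan is the one that
Goncharov and Manin~\cite{GonMan} used for moduli spaces of genus $0$:
we compactify so that the poles of the integrand move away from the
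domain of integration. Our compactification is a variant of the
wonderful models of De~Concini, Procesi and
Gaiffi~\cite{DeCPro,DeCGai}. We need it over $\Z[1/N]$, so we construct
it in full. Throughout the section, $N$ is $1$ or $2$.

\subsection{Mixed Tate motives and their periods}

We begin with some vocabulary and the two known results that we use.

Call a variety over $\Q$ a {\em Tate variety} if its motive with
compact supports lies in the triangulated category generated by the
Tate motives $\Q(i)$. Only three standard rules are needed. Affine
spaces are Tate. A product of Tate varieties is Tate. If $Z$ is closed
in $V$ and two of the varieties $V$, $Z$, $V \setminus Z$ are Tate,
then so is the third. In particular, split tori are Tate. By induction
we also get the following rule.

\medskip
\noindent
$(*)$ If $V$ and all intersections of the closed subvarieties
$Z_1, \dots, Z_q \subset V$ are Tate, then
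$V \setminus (Z_1 \cup \dots \cup Z_q)$ is Tate.

\begin{definition}
A {\em good pair} is a smooth projective scheme $Y$ over $\Z[1/N]$
with a divisor $D$ that has strict normal crossings relative to
$\Z[1/N]$, such that $Y_\Q$ and all intersections of components of
$D_\Q$ are Tate.
\end{definition}

\begin{proposition}[\cite{GonMan,DelGon}] \label{motive}
Let $(Y,D)$ be a good pair of relative dimension $n$. Write $D = A \cup B$, where $A$ and $B$
are unions of components and have no component in common. Then
$H^n(Y \setminus A, \, B \setminus A)$ is a mixed Tate motive over
$\Z[1/N]$, with weights between $0$ and $2n$.
\end{proposition}

Let us recall the reasons. The motive of the pair
$(Y \setminus A, B \setminus A)$ over $\Q$ is built, by the Gysin and
Mayer--Vietoris triangles, from Tate twists of the motives of $Y$ and
of the intersections of components of $D$. So its cohomology objects
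are mixed Tate motives over $\Q$. The pair $(Y,D)$ has good reduction
at every prime $p \nmid N$, so their $l$-adic realizations,
$l \neq p$, are unramified at $p$. By~\cite[\S 1]{DelGon}, a mixed
Tate motive with this property is unramified at $p$.

The second result is deep. It is due to Brown~\cite{BrownMT} for $N=1$
and to Deligne~\cite{Deligne} for $N=2$. They showed that the real
effective motivic periods of mixed Tate motives over $\Z[1/N]$ are
spanned, weight by weight, by the motivic multiple zeta values,
alternating if $N=2$. (See~\cite{BrownSV,Glanois} for this
formulation.) Passing to numbers gives the following.

\begin{theorem}[Brown, Deligne] \label{BD}
Let $\cM$ be a mixed Tate motive over $\Z[1/N]$ with weights between
$0$ and $2n$. Let $\omega$ be a rational element of its de Rham
realization. Let $\sigma$ be a rational element of the dual of its
Betti realization, invariant under complex conjugation. Then
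$\langle \omega, \sigma \rangle \in \cZ^{(N)}_{\leq n}$. If $\omega$
lies in the $n$th step of the Hodge filtration, then
$\langle \omega, \sigma \rangle \in \cZ^{(N)}_n$.
\end{theorem}

\subsection{Compactifying the torus}

Let $\ell_1, \dots, \ell_m$ be a system of level $N$ on a lattice
$\Lambda$ of rank $n$. Any independent subset of the system can be
completed to $n$ independent forms. This has the following
consequence.

\medskip
\noindent
$(**)$ If $\lambda \in \Lambda^*$ is a rational combination of some
independent forms of the system, then $N\lambda$ is an integer
combination of them. In particular, the torsion of the quotient of
$\Lambda^*$ by any set of forms of the system is killed by $N$.
\medskip

Let $T$ be the split torus over $\Z[1/N]$ with character lattice
$\Lambda^*$, and let $\chi_j$ be the character given by $\ell_j$.
Denote by $U \subset T$ the open set where all the functions
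$\chi_j - 1$ are invertible.

\begin{proposition} \label{compact}
There is a good pair $(Y,D)$ with $Y \setminus D = U$.
\end{proposition}

\paragraph{Proof.}
{\em Construction.} The hyperplanes $\ell_j = 0$ cut
$\Lambda \otimes \R$ into a complete fan. It is the normal fan of the
polytope $\sum [0,\ell_j]$, so it is projective. Choose a regular
projective subdivision, and let $X \supset T$ be the corresponding
toric scheme. It is smooth and projective over $\Z[1/N]$. It is
covered by affine spaces with coordinates $z_1, \dots, z_n$, in which
$T$ is the set where $z_1 \cdots z_n$ is invertible.

Each $\ell_j$ has a constant sign on each cone of the fan. So in each
chart one of $\chi_j$, $\chi_j^{-1}$ is a monomial with nonnegative
exponents. Let $f_j$ be this monomial minus $1$. On the intersection
of two charts the two functions $f_j$ differ by a unit. Therefore the
ideals $(f_i, f_j)$ are well defined on $X$. We let $Y$ be the blow-up
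of $X$ along the product of all these ideals. It is an integral
projective scheme, and $Y \to X$ is an isomorphism over $U$. Put
$D = Y \setminus U$.

\medskip

{\em Local coordinates.} Take a point $y \in Y$, in any
characteristic, and a chart containing its image $x \in X$. Put
$$
Z = \{ i : z_i(x) = 0 \}, \qquad J = \{ j : f_j(x) = 0 \} .
$$
For $j \in J$ the monomial $\chi_j^{\pm 1}$ equals $1$ at $x$, so it
does not involve the variables $z_i$, $i \in Z$. Let $X'$ be the open
subset of the chart where the following functions are invertible:
$$
z_i \;\; (i \notin Z), \qquad f_j \;\; (j \notin J), \qquad
1 + \chi_j + \dots + \chi_j^{N-1} \;\; (j \in J).
$$
It contains $x$, because $N$ is invertible. On $X'$ we may and do take
$f_j = \chi_j - 1$ for $j \in J$.

Every ideal $(f_i,f_j)$ is invertible on $Y$. In the local ring of $y$
it is therefore generated by $f_i$ or by $f_j$. So we can list the
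elements of $J$ in such an order that each $f_j$ is divisible, at $y$,
by all the later ones. Go through the list and keep $j$ whenever
$\ell_j$ is not a rational combination of the earlier forms. Renumber
the system so that the kept indices are $1, \dots, r$, in this order.
Thus $f_{i+1}$ divides $f_i$ at $y$ for $i < r$.

By $(**)$, for each $j \in J$ we have
$$
N \ell_j = c_{j1}\ell_1 + \dots + c_{jp}\ell_p, \qquad
c_{ji} \in \Z, \quad c_{jp} \neq 0,
$$
for some $p = p(j) \leq r$. The index $p$ equals $j$ or precedes it in
the list, so $f_j$ divides $f_p$ at $y$. On $X'$ we have
\begin{equation} \label{relation}
(1 + \chi_j + \dots + \chi_j^{N-1}) \, f_j
= \prod_{i \leq p} (1+f_i)^{c_{ji}} - 1 .
\end{equation}
Hence $f_j$ belongs to the ideal $(f_1, \dots, f_p)$, which is
generated by $f_p$ at $y$. We conclude that $f_j/f_{p(j)}$ is a unit
at $y$.

Let $Y'$ be the open set of points of $Y$ over $X'$ at which the
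quotients $f_i/f_{i+1}$, $i<r$, are regular and the quotients
$f_j/f_{p(j)}$, $j \in J$, are units. We have just seen that
$y \in Y'$. We now describe $Y'$ explicitly.

By $(**)$, the forms $\ell_1, \dots, \ell_r$ remain independent modulo
every prime not dividing $N$. So the functions $z_i$, $i \in Z$, and
$f_1, \dots, f_r$ define a smooth morphism $X' \to \A^{|Z|+r}$. Let
$V \subset X' \times \A^r$ be given by the equations
$$
f_i = u_i u_{i+1} \cdots u_r, \qquad i = 1, \dots, r.
$$
By base change, the functions $z_i$, $i \in Z$, and $u_1, \dots, u_r$
define a smooth morphism $V \to \A^{|Z|+r}$. By~(\ref{relation}), we
have $f_j = g_j f_{p(j)}$ on $V$ for $j \in J$, with $g_j$ regular.
Let $V' \subset V$ be the open set where all the $g_j$ are invertible.

On $V'$ every ideal $(f_i,f_j)$ is generated by a monomial in the
variables $u$. The universal property of the blow-up gives a morphism
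$V' \to Y$, whose image lies in $Y'$. The formulas
$u_i = f_i/f_{i+1}$, $u_r = f_r$ give a morphism $Y' \to V'$. These
morphisms are inverse to each other over $U$, whose preimage is dense
in both schemes. Both schemes are reduced and separated, so
$Y' \simeq V'$. In $V'$ the set $D$ is given by
$$
u_1 \cdots u_r \prod_{i \in Z} z_i = 0 .
$$
Thus $Y$ is smooth over $\Z[1/N]$, and $D$ is a relative divisor with
strict normal crossings.

\medskip

{\em The strata are Tate.} From now on we work over $\Q$. Let
$Y^{(q)}$ be the set of points lying on exactly $q$ components of $D$,
and call the connected components of the sets $Y^{(q)}$ {\em strata}.
The variety $Y$ and the intersections of components of $D$ are unions
of strata. They are filtered by the closed subsets where $q$ is at
least a given number. So it is enough to prove that every stratum is
Tate.

To a point $y$ attach three data: the $T$-orbit $O \subset X$ of its
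image, the set $J$, and the divisibility relations at $y$ between the
$f_j$, $j \in J$. Let $E$ be the set of all points with given data.
The choices made above can be made in the same way for all points of
$E$, so $E$ lies in a single chart $V'$. In this chart $f_j$ is a unit
times $u_{p(j)} \cdots u_r$. So the data amount to saying which of the
coordinates vanish, and
$$
E = \{ z_i = 0 \;\; (i \in Z), \quad u_i = 0 \;\; (i \in K), \quad
u_i \neq 0 \;\; (i \notin K) \} \subset V'
$$
for some $K \subset \{1, \dots, r\}$, with $r \in K$ if $r>0$. This
set is open in $Y^{(q)}$ for $q = |Z|+|K|$. Thus the sets $E$
partition each $Y^{(q)}$ into open subsets, and the strata are the
connected components of the sets $E$.

Let $W \subset O$ be the set where $f_j = 0$ for $j \in J$ and
$f_j \neq 0$ for $j \notin J$. By~(\ref{relation}), it is also the
subset of $O \cap X'$ where $f_1 = \dots = f_r = 0$. Hence $E$ is the
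open subset of $W \times \Gm^{r-|K|}$ where all the $g_j$ are nonzero.

We claim that this condition involves only the second factor. On $V$
the right-hand side of~(\ref{relation}) equals $\sum_i c_{ji}f_i$
modulo $f_p^2$. Dividing by $f_p$ and setting $u_r=0$, we get
$$
N g_j = \sum_{i \leq p} c_{ji} \, u_i u_{i+1} \cdots u_{p-1} .
$$
Let $\kappa(i)$ be the smallest element of $K$ that is not less than
$i$, and put $v_i = u_i \cdots u_{\kappa(i)-1}$. Then $v_i = 1$ for
$i \in K$, while the $v_i$, $i \notin K$, are coordinates on
$\Gm^{r-|K|}$. The product $u_i \cdots u_{p-1}$ equals $v_i/v_p$ if
$\kappa(i) = \kappa(p)$, and vanishes otherwise. So $v_p g_j$ is an
affine function of the coordinates $v_i$ with rational coefficients.
Therefore $E = W \times H$, where $H$ is the complement of a finite
set of rational hyperplanes in an affine space. The variety $H$ is
geometrically connected, and it is Tate by $(*)$.

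Finally, $O$ is a split torus whose character lattice is a sublattice
of $\Lambda^*$. Each $f_j$ either equals $-1$ on $O$, or vanishes
exactly on the kernel of a character $\chi_j$ of $O$. By $(**)$, and
since $N \leq 2$, any intersection of such kernels is the product of a
split torus and of several copies of $\{\pm 1\}$. So all its connected
components are split tori. By $(*)$, every connected component of $W$
is Tate, and hence so is every stratum. \cqfd

\subsection{The integral as a period}

\paragraph{Proof of Theorem~\ref{periods}.}
We may assume that $C$ is not empty. Take the good pair $(Y,D)$ of
Proposition~\ref{compact}. The exponential map identifies
$\Lambda \otimes \R$ with the identity component of $T(\R)$, and
$e^{\ell_j}$ with $\chi_j$. It sends the cone $C$ onto a connected
component $\sigma$ of $U(\R)$. Let $\xi_1, \dots, \xi_n$ be a basis of
characters of $T$. Then $F \, dx$ becomes the regular algebraic form
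$$
\omega = F \; \frac{d\xi_1}{\xi_1} \wedge \dots \wedge
\frac{d\xi_n}{\xi_n}
$$
on $U_\Q$, and our integral is $\int_\sigma \omega$.

Let $\overline\sigma$ be the closure of $\sigma$ in the compact
manifold $Y(\R)$. Let $B$ be the union of the components of $D$ that
meet $\overline\sigma$, and $A$ the union of the others.

The form $\omega$ has no pole along a component $B_0$ of $B$. Indeed,
near a point of $\overline\sigma \cap B_0$ choose real analytic
coordinates in which $D$ is a union of coordinate hyperplanes. The set
$\sigma$ is open and closed in the complement of $D$ in $Y(\R)$. So it
contains one of the small orthants cut out by these hyperplanes. One
facet of this orthant is an open subset of $B_0(\R)$, and is therefore
Zariski dense in $B_0$. Suppose that $\omega$ has a pole along $B_0$.
Then the facet contains a point that lies on no other component of $D$
and at which the leading coefficient of the pole is nonzero. The
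integral of $|\omega|$ over $\sigma$ diverges near this point,
contrary to our assumption.

Thus $\omega$ is a regular form of top degree on $Y_\Q \setminus A$.
It defines a rational de Rham class of
$$
\cM = H^n(Y \setminus A, \, B \setminus A).
$$
The set $\overline\sigma$ is compact and semialgebraic, it does not
meet $A$, and $\overline\sigma \setminus \sigma \subset B$. So it
defines a relative homology class. This class is invariant under
complex conjugation, because $\overline\sigma$ consists of real
points. Our integral is the pairing of the two classes. By
Proposition~\ref{motive} and Theorem~\ref{BD}, it belongs to
$\cZ^{(N)}_{\leq n}$.

For the last assertion, renumber the forms so that
$S = \{1, \dots, q\}$ and $\ell_1, \dots, \ell_n$ are independent.
Since $d\log(1-\chi^{-1}) = (\chi-1)^{-1} d\log\chi$, the form
$\omega$ is a rational multiple of
$$
d\log(1-\chi_1^{-1}) \wedge \dots \wedge d\log(1-\chi_q^{-1}) \wedge
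d\log\chi_{q+1} \wedge \dots \wedge d\log\chi_n .
$$
All the functions under the logarithms are invertible on $U$. So
$\omega$ has at most simple poles along $D$, and it is a section of
$\Omega^n_Y(A) = \Omega^n_Y(\log D)(-B)$. The de Rham realization of
$\cM$ is the hypercohomology of the complex
$\Omega^\bullet_Y(\log D)(-B)$, and the Hodge filtration is induced by
the degree of forms. Hence the class of $\omega$ lies in its $n$th
step. By Theorem~\ref{BD}, the integral belongs to $\cZ^{(N)}_n$.
\cqfd

\end{document}
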